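\documentclass[prb,aps,preprint,amsmath,amssymb]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\Sob}{\mathcal{H}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{An Exact Criterion for Bound States at Threshold under Coulomb Repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$--particle Hamiltonians with Coulomb interactions and additional
forces that fall off faster than $1/r$, for arbitrary masses and statistics.
We prove that the eigenfunctions at or below the lowest dissociation threshold
stay localized under all small changes of the Hamiltonian if and only if every
lowest break--up channel contains at least two charged fragments, and these all
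have the same sign. A level that reaches such a threshold becomes a bound state
there. The number of fragments is arbitrary, some of them may be neutral, and
no spectral gap or decay is assumed for them. We find the decay rate of the
threshold states and show that it is exact for positive ground states. As a
consequence, an atom with $N_e$ electrons and any nuclear mass has a ground
state at a critical charge $Z_{cr}$ whenever $Z_{cr}<N_e-1$, as conjectured by
Gridnev. For three Coulomb charges we decide the existence of a threshold state
at every point of the stability border.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Gridnev \cite{gridnev} proved that a many--particle bound state which approaches
the lowest dissociation threshold does not spread if the threshold corresponds
to a break--up into two clusters with charges of the same sign. His theorem
requires a spectral gap for the clusters, a uniform exponential bound on their
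wave functions, and pair potentials whose non--Coulomb part falls off faster
than $r^{-3/2}$. It implies that an atom with $N_e$ electrons has a ground state
at a critical nuclear charge $Z_{cr}\in(N_e-2,N_e-1)$, which extends the
two--electron result of Refs.~\onlinecite{hos,fls}. He conjectured that the
lower bound on $Z_{cr}$ is unnecessary.

For an infinitely heavy nucleus, Bellazzini, Frank, Lieb and Seiringer
\cite{bfls} obtained a ground state under the condition $Z_{cr}<N_e-K$, where
$K$ is the largest number of electrons that can be removed at no cost in energy.
They expected this condition to be optimal. Under the same condition
Hundertmark, Jex and Lange \cite{hjl1} proved stretched exponential upper bounds,
and indicated an extension to nuclei at least as heavy as all the electrons
together. For helium--type systems with a fixed nucleus they found sharp
two--sided bounds \cite{hjl2}. Thresholds of two--cluster type are analyzed in
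detail by Skibsted and Wang \cite{sw}. In the opposite direction, Goto
\cite{goto}, building on Ref.~\onlinecite{ho}, showed that bosonic atoms and
molecules with fixed nuclei have no ground state at threshold when
$Z_{cr}=N_e-1$.

Here we treat general systems and thresholds of arbitrary cluster structure.
Theorem~\ref{th:main} removes the gap and decay assumptions of
Ref.~\onlinecite{gridnev}, admits any number of fragments, and gives a condition
on their charges that is necessary as well as sufficient. It also gives a decay
bound with an explicit constant. Theorem~\ref{th:pos} shows that this constant
is exact for positive ground states, and that for these a break--up into two
fragments, one of them neutral, rules out a bound state at threshold.
Theorem~\ref{th:atom} proves Gridnev's conjecture for every nuclear mass.

The main step is a lower bound on the Hamiltonian by a repulsive Coulomb tail.
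An inequality of this kind for atoms is the key lemma of Ref.~\onlinecite{bfls}.
Localization in cones, and the idea that a subsystem without a virtual level
supplies positive energy, come from work on the finiteness of the discrete
spectrum \cite{zhislin,vz,bbv}. Our induction shows that only those break--ups
matter in which all fragments have normalizable ground states. This is what
yields the exact condition and the exact constant. Decay then follows by Agmon's
method \cite{agmon}, as in Ref.~\onlinecite{hjl1}. For lower bounds we use the
geometric mean of a positive solution. In Refs.~\onlinecite{lieb,goto} this mean
is taken over a sphere; we take it also over the internal coordinates of the
fragments.

Sec.~\ref{sec:2} contains the definitions, the main theorem and three
preparatory lemmas. The Coulomb tail is derived in Sec.~\ref{sec:3}, and
Theorem~\ref{th:main} is proved in Sec.~\ref{sec:4}. Sec.~\ref{sec:5} deals with
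positive ground states and Sec.~\ref{sec:6} with three charges and negative
ions. The lower bound on positive solutions is proved in Appendix~\ref{sec:A}.

Physically, the theorem covers thresholds such as core${}+p+p$,
$\alpha+\alpha+\alpha$ and $\alpha+\alpha+n$ in cluster models of nuclei. The
last example shows that two repelling fragments keep the whole state localized,
including the neutral particle.

\section{Formulation of the Main Theorem}\label{sec:2}

Consider $N\geq2$ particles with positions $r_i\in\mathbb{R}^3$, masses $m_i$
and charges $q_i$, and set $\hbar=1$. At most one mass may be infinite. For a
cluster $A$, that is, a nonempty set of particles, let $X^A$ be the space of
positions $(r_i)_{i\in A}$ modulo common translations, with the Euclidean norm
\[
 |x^A|^2=\min_{c\in\mathbb{R}^3}\sum_{i\in A}2m_i|r_i-c|^2 .
\]
If $m_i=\infty$, one takes $c=r_i$ and omits that term. For the whole system we
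write $X$ and $x$, and we put $\jb{x}=1+|x|$. The Hamiltonian without the center
of mass motion is
\begin{equation}\label{ham}
 H=-\Delta+\sum_{i<j}\frac{q_iq_j}{|r_i-r_j|}+\sum_{\#S\geq2}U_S(x^S).
\end{equation}
The last sum runs over clusters $S$, so many--body forces are allowed. The $U_S$
are real functions. Let $G$ be the group of permutations of identical particles;
it preserves the masses, charges, spins and the collection of potentials. The
operator $H$ acts on spinor--valued functions that are symmetric in identical
bosons and antisymmetric in identical fermions. Its form domain $\Dom$ consists
of the functions of this kind in the Sobolev space $\Sob^1(X)$.

Let $H_n$ be Hamiltonians of the same form, with the same spins and statistics.
One may think of $H_n=H(\lambda_n)$ and $H=H(\lambda_{cr})$. Quantities
belonging to $H_n$ carry the index $n$, but norms on $X$ always refer to the
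masses of $H$. We call $H_n\to H$ an \emph{admissible family} if the following
holds.
\begin{itemize}
\item[R1] $1/m_{i,n}\to1/m_i$ and $q_{i,n}q_{j,n}\to q_iq_j$ for all $i\neq j$.
\item[R2] $U_{S,n}\to U_S$ in $L^1_{loc}(X^S)$, and
$|U_{S,n}|,|U_S|\leq\tilde U_S$, where multiplication by
$(\jb{x^S}\tilde U_S)^{1/2}$ is compact from $\Sob^1(X^S)$ to $L^2(X^S)$.
\end{itemize}
We always assume that the constant family $H_n=H$ is admissible. The compactness
in R2 holds if $\tilde U_S$ is bounded and $o(1/|x^S|)$. For a pair it also holds
if $\jb{r}\tilde U_S$ is the sum of an $L^2$ function and a bounded function
vanishing at infinity.

Each cluster $A$ has its own Hamiltonian $H^A$ of the form (\ref{ham}), with the
statistics inherited from the system. Put $E(A)=\inf\sigma(H^A)$ and
$Q_A=\sum_{i\in A}q_i$. We say that $A$ \emph{has a ground state} if $E(A)$ is an
eigenvalue of $H^A$. A single particle has $E(A)=0$ and counts as having a ground
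state. By a \emph{decomposition} $a$ we mean a partition into at least two
clusters, and we set
\[
 E(a)=\sum_{A\in a}E(A),\qquad \Sigma=\min_aE(a),\qquad E=\inf\sigma(H).
\]
The threshold $\Sigma(A)$ of a cluster with $\#A\geq2$ is defined in the same
way. The HVZ theorem \cite{reed,cfks} states that
$\inf\sigma_{ess}(H^A)=\Sigma(A)$. (Its usual geometric proof applies under R2,
by Lemmas~\ref{lem:1} and \ref{lem:2} below.) Thus $E(A)\leq\Sigma(A)$, and
equality holds if $A$ has no ground state.

A \emph{channel} is a decomposition $a$ with $E(a)=\Sigma$ in which every cluster
has a ground state. Its clusters are called \emph{fragments}. The ground state of
a fragment may be degenerate and may lie at the fragment's own threshold.
Channels exist: take a decomposition with $E(a)=\Sigma$ and the largest number of
clusters. The same definitions apply to each cluster, and we have the following
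\emph{refinement rule}. If $E(a)=\Sigma$, and every $A\in a$ without a ground
state is replaced by any one of its own channels, the result is a channel of $H$.

A channel is \emph{repulsive} if at least two of its fragments are charged and no
two have charges of opposite sign. To measure the repulsion, let $X_a\subset X$
consist of the configurations $y$ in which all particles of each $A\in a$ sit at
one point $y_A$. Let $X_a'$ be the subset where these points are distinct. Define
\begin{equation}\label{kappa}
 W_a(y)=\sum_{\{A,A'\}\subset a}\frac{Q_AQ_{A'}}{|y_A-y_{A'}|},\qquad
 \kappa=\inf\{W_a(y)\,|\;a\text{ a channel},\ y\in X_a',\ |y|=1\}.
\end{equation}
Then $\kappa>0$ exactly when all channels are repulsive. Indeed,
$W_a\geq c/|y|$ with $c>0$ for a repulsive channel, $W_a=0$ if at most one
fragment is charged, and $W_a<0$ when two opposite charges are much closer to
each other than to the rest. A channel of two fragments with reduced mass $\mu$
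contributes the value $\sqrt{2\mu}\,Q_AQ_{A'}$ to the infimum.

As in Ref.~\onlinecite{gridnev}, a normalized sequence $\psi_n$ \emph{does not
spread} if $\limsup_n\int_{|x|>R}|\psi_n|^2\to0$ as $R\to\infty$.

\begin{theorem}\label{th:main}
The following statements are equivalent.
\begin{itemize}
\item[(i)] All channels of $H$ are repulsive.
\item[(ii)] For every admissible family $H_n\to H$, no sequence of normalized
eigenfunctions $H_n\psi_n=\En_n\psi_n$ with $\En_n\leq\Sigma_n$ spreads.
\end{itemize}
If they hold, then every sequence as in (ii) satisfies
\begin{equation}\label{decay}
 \limsup_{n\to\infty}\bigl\|e^{2\sqrt{\beta|x|}}\psi_n\bigr\|<\infty
 \qquad(0<\beta<\kappa),
\end{equation}
and has a subsequence converging in $\Sob^1$ to a normalized eigenfunction of
$H$. If $\En_n-\Sigma_n\to0$, this eigenfunction is a bound state at the
threshold $\Sigma$. Moreover, $H$ has only finitely many eigenvalues in
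$(-\infty,\Sigma]$, counted with multiplicity.
\end{theorem}

\begin{remark}
This contains Theorem~1 of Ref.~\onlinecite{gridnev}. The gap assumed there
forces every channel to have two fragments, and these are assumed to repel. The
convergence of the total potential assumed there implies that of each $U_{ij}$
and each $q_iq_j$, as one sees by moving the other particles far away.
\end{remark}

We write $\hf_n[f]=(f,(H_n-\Sigma_n)f)$ and $\hf[f]=(f,(H-\Sigma)f)$, in the sense
of forms, for all $f\in\Sob^1(X)$. Throughout, $\chi$ is a fixed smooth function
with $0\leq\chi\leq1$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.

\begin{lemma}\label{lem:1}
For an admissible family, $H_n^A\to H^A$ in the norm of operators from $\Sob^1$
to $\Sob^{-1}$. In particular $E_n(A)\to E(A)$ and $\Sigma_n(A)\to\Sigma(A)$.
There is a constant $C_0$ such that
\begin{equation}\label{coerc}
 \|f\|_{\Sob^1}^2\leq C_0\bigl(\hf_n[f]+C_0\|f\|^2\bigr)
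\end{equation}
for all $n$. There is also $\delta(L)\to0$, $L\to\infty$, such that
\begin{equation}\label{tail}
 (f,\tilde U_Sf)\leq\delta(L)L^{-1}\|f\|_{\Sob^1}^2
 \quad\text{if $f$ vanishes for $|x^S|<L$.}
\end{equation}
\end{lemma}

\begin{proof}
The operator $T=\tilde U_S^{1/2}(1-\Delta)^{-1/2}$ is compact on $L^2(X^S)$.
Write $U_{S,n}-U_S=b_n\tilde U_S$, where $|b_n|\leq2$ and $b_n=0$ on the zero set
of $\tilde U_S$. By R2, $b_n\to0$ strongly as a multiplication operator, so
$T^*b_nT\to0$ in norm. The kinetic and Coulomb terms converge by R1 and Hardy's
inequality. Both $\tilde U_S$ and the Coulomb potential have relative form bound
zero. This gives (\ref{coerc}), and the variational principle gives the
convergence of the energies. For (\ref{tail}) take $\delta(L)$ to be the squared
norm of $\mathbf{1}_{\{|x^S|\geq L\}}(\jb{x^S}\tilde U_S)^{1/2}$ from $\Sob^1$ to
$L^2$, which tends to zero by compactness. The estimates pass from $X^S$ to larger
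spaces by integration over the remaining variables.
\end{proof}

For a decomposition $a$ we have the orthogonal splitting $X=X^a\oplus X_a$, with
$X^a\cong\bigoplus_{A\in a}X^A$, and we write $x=(x^a,y)$. Separating the centers
of mass of the clusters gives
\begin{equation}\label{split}
 H_n=\sum_{A\in a}H_n^A+T_{a,n}+I_{a,n}.
\end{equation}
Here $T_{a,n}\geq0$ is the kinetic energy of the centers of mass, and $I_{a,n}$
collects the interactions that involve more than one cluster. Let $G_a\subset G$
be the subgroup preserving each cluster of $a$. A function is
\emph{$G_a$--symmetric} if it has the prescribed symmetry under $G_a$. Every unit
vector $e\in X$ lies in exactly one $X_a'$, and its stabilizer in $G$ is $G_a$.
We use the sets
\[
 \Gamma(e,\rho,r)=\bigl\{x\,\big|\;\bigl|x/|x|-e\bigr|\leq\rho,\
 r\leq|x|\leq4r\bigr\}.
\]
On such a set $|x^a|\leq\rho|x|$.

\begin{lemma}\label{lem:2}
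Let $e\in X_a'$ be a unit vector and $\varepsilon>0$. There is $\rho>0$ such
that, for all large $n$ and $r$ and all $f\in\Sob^1$ supported in
$\Gamma(e,\rho,r)$,
\[
 \bigl|(f,I_{a,n}f)-W_a(e)(f,|x|^{-1}f)\bigr|
 \leq\varepsilon r^{-1}\|f\|_{\Sob^1}^2 .
\]
\end{lemma}

\begin{proof}
The Coulomb part of $|x|I_{a,n}(x)$ is homogeneous of degree zero. Near $e$ it
depends continuously on $x$ and on the products of the charges, and at $x=e$ it
tends to $W_a(e)$. If $S$ meets two clusters of $a$, then $e^S\neq0$. Hence
$|x^S|\geq cr$ on $\Gamma(e,\rho,r)$ for small $\rho$, and (\ref{tail}) applies.
\end{proof}

\begin{lemma}\label{lem:3}
(a) Suppose that all clusters of a decomposition $a$ have ground states. Let
$e\in X_a'$ be a unit vector and $\varepsilon>0$. For every large $r$ there is a
nonzero $f\in\Dom$, supported in $\{r\leq|x|\leq4r\}$, with
\[
 (f,(H-E(a))f)\leq(W_a(e)+\varepsilon)(f,|x|^{-1}f).
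\]
(b) If a channel contains two fragments of opposite charge, then it has no other
fragments and $E<\Sigma$.
\end{lemma}

\begin{proof}
(a) Let $\varphi(x^a)$ be a product of normalized ground states of the clusters,
and let $d=\dim X_a$. Put $\xi(x)=\chi(|x-2re|/(\rho r))$ and $f_0=\xi\varphi$.
For small $\rho$ this function is $G_a$--symmetric and supported in
$\Gamma(e,2\rho,r)$. For large $r$ we have $\|f_0\|^2\geq c(\rho r)^d$ and
$\|f_0\|_{\Sob^1}\leq C\|f_0\|$, where $c$ and $C$ do not depend on $\rho$. Since
$(H-I_a-E(a))\varphi=0$,
\[
 (f_0,(H-I_a-E(a))f_0)=\|\varphi\nabla\xi\|^2=O(r^{-2})\|f_0\|^2 .
\]
By Lemma~\ref{lem:2}, $f_0$ satisfies the required inequality if $\rho$ is small
and $r$ is large. For small $\rho$ the images of its support under different
cosets of $G_a$ are disjoint. The projection of $f_0$ onto $\Dom$ is therefore
nonzero and satisfies the same inequality.

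(b) Let $Q_AQ_{A'}<0$. Part (a), applied to the system $A\cup A'$, gives
$E(A\cup A')<E(A)+E(A')$. If there were further fragments, merging $A$ and $A'$
would give a decomposition with energy below $\Sigma$, which is impossible.
\end{proof}

\section{Lower Bound on the Energy at Large Distances}\label{sec:3}

We shall prove that for suitable $\gamma,R>0$ and all large $n$
\begin{equation}\label{barrier}
 \hf_n[f]\geq\gamma\,(f,|x|^{-1}f)
 \quad\text{for all $f\in\Dom$ vanishing for $|x|<R$.}
\end{equation}
The proof is an induction on $N$ that uses the consequences of (\ref{barrier})
for subsystems, so we derive these first. Below, $|\nabla\xi|_n$ is the length of
the gradient with respect to the masses of $H_n$. By R1,
$|\nabla\xi|_n\leq(1+o(1))|\nabla\xi|$.

\begin{lemma}\label{lem:4}
Suppose that (\ref{barrier}) holds for all large $n$. Let $0\leq t_n\to0$, and let
$\psi_n\in\Dom$ be normalized with
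\[
 (H_n-t_n\jb{x}^{-1})\psi_n=\En_n\psi_n,\qquad\En_n\leq\Sigma_n .
\]
Then $\limsup_n\|e^{2\sqrt{\beta|x|}}\psi_n\|<\infty$ for $0<\beta<\gamma$. A
subsequence of $\psi_n$ converges in $\Sob^1$ to a normalized eigenfunction of
$H$, whose eigenvalue is the limit of $\En_n$ along the subsequence and does not
exceed $\Sigma$.
\end{lemma}

\begin{proof}
Fix $\beta<\beta'<\gamma$. For $L>2R$ put
\[
 \xi(x)=\Bigl[1-\chi\Bigl(\frac{|x|}{2R}\Bigr)\Bigr]
 \exp\Bigl(2\sqrt{\beta'\min\{|x|,L\}}\Bigr).
\]
This function is bounded, Lipschitz and $G$--invariant, and it vanishes for
$|x|\leq R$. We have $|\nabla\xi|^2\leq\beta'|x|^{-1}\xi^2+C$, with $C$ independent
of $L$. Testing the eigenvalue equation with $\xi^2\psi_n$ gives
\[
 \hf_n[\xi\psi_n]=(\En_n-\Sigma_n)\|\xi\psi_n\|^2
 +t_n(\xi\psi_n,\jb{x}^{-1}\xi\psi_n)+(\psi_n,|\nabla\xi|_n^2\psi_n).
\]
Together with (\ref{barrier}) this yields
\[
 (\gamma-\beta'-o(1))\,(\xi\psi_n,|x|^{-1}\xi\psi_n)\leq2C
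\]
for large $n$, uniformly in $L$. Letting $L\to\infty$ and using $\beta<\beta'$, we
obtain the weighted bound.

By (\ref{coerc}) the sequences $\|\psi_n\|_{\Sob^1}$ and $\En_n$ are bounded. The
weighted bound and Rellich's theorem give a subsequence along which
$\psi_n\to\psi$ in $L^2$ and $\En_n\to\En\leq\Sigma$. For a large constant $b$,
\[
 \psi_n=(H_n+b)^{-1}\bigl(\En_n+b+t_n\jb{x}^{-1}\bigr)\psi_n .
\]
By Lemma~\ref{lem:1} the resolvents converge in norm as operators from
$\Sob^{-1}$ to $\Sob^1$. Hence $\psi_n\to\psi$ in $\Sob^1$ and $H\psi=\En\psi$.
\end{proof}

\begin{lemma}\label{lem:5}
Let $H_n\to H$ be admissible and $\kappa>0$.

(a) For every $\gamma\in(0,\kappa)$ there is $R$ such that (\ref{barrier}) holds
for all large $n$.

(b) If in addition $H$ has no eigenvalue in $(-\infty,\Sigma]$, there is $c>0$
such that $\hf_n[f]\geq c(f,\jb{x}^{-1}f)$ for all $f\in\Dom$ and all large $n$.
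\end{lemma}

\begin{proof}
We first show that (a) implies (b) for the same system. If (b) fails, then along
a subsequence there are $t_n\downarrow0$ such that $H_n-t_n\jb{x}^{-1}$ has
spectrum below $\Sigma_n$. Since $\jb{x}^{-1}$ is relatively form compact, this
spectrum consists of eigenvalues. Lemma~\ref{lem:4} then gives an eigenvalue of
$H$ in $(-\infty,\Sigma]$, a contradiction.

It remains to prove (a), and by induction we may use (b) for all proper
subsystems with at least two particles. For $N=2$ there are no such subsystems.

\emph{Step 1: the internal energy of the clusters.} Let $e$ be a unit vector, and
let $a$ be the decomposition with $e\in X_a'$. We claim that for all sufficiently
small $\rho$, and then for all large $r$ and $n$,
\begin{equation}\label{local1}
 \Bigl(f,\Bigl[\sum_{A\in a}H_n^A-\Sigma_n\Bigr]f\Bigr)
 \geq(\kappa-W_a(e))\,(f,|x|^{-1}f)
\end{equation}
for all $G_a$--symmetric $f\in\Sob^1$ supported in $\Gamma(e,\rho,r)$. On such
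functions $H_n^A\geq E_n(A)$, and by definition $E_n(a)\geq\Sigma_n$. There are
three cases.

\emph{Case 1: $E(a)>\Sigma$.} By Lemma~\ref{lem:1}, $E_n(a)-\Sigma_n$ stays above
a positive constant for large $n$. So (\ref{local1}) holds for large $r$.

\emph{Case 2: $E(a)=\Sigma$, and some $A\in a$ has no ground state and has at
least two charged fragments in each of its channels.} By the refinement rule,
each channel of $A$ is part of a channel of $H$, so it contains no opposite
charges. Thus all channels of $A$ are repulsive. Since $E(A)=\Sigma(A)$ is not an
eigenvalue of $H^A$, part (b) applies to $A$ and gives
\[
 H_n^A\geq\Sigma_n(A)+c\jb{x^A}^{-1}\geq E_n(A)+c\jb{x^A}^{-1}
\]
for large $n$. If $r\geq1/\rho$, then $\jb{x^A}\leq2\rho|x|$ on
$\Gamma(e,\rho,r)$. The left side of (\ref{local1}) is therefore at least
$c(2\rho)^{-1}(f,|x|^{-1}f)$, which suffices for small $\rho$.

\emph{Case 3: $E(a)=\Sigma$, and every $A\in a$ without a ground state has a
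channel with at most one charged fragment.} Replace each such $A$ by such a
channel. This produces a channel $b$ of $H$, with $b=a$ if nothing was replaced.
Two fragments of $b$ in the same cluster of $a$ do not contribute to $W_b$,
because one of them is neutral. Hence $W_b(y)\to W_a(e)$ as unit vectors
$y\in X_b'$ tend to $e\in X_b$. It follows that $W_a(e)\geq\kappa$. Now
(\ref{local1}) holds because its left side is nonnegative.

\emph{Step 2: the bound in one cone.} Fix $\gamma<\gamma'<\kappa$ and
$\varepsilon>0$. For small $\rho$, large $r$ and $n$, and $f$ as in Step 1, the
splitting (\ref{split}), Lemma~\ref{lem:2} and (\ref{local1}) give
\[
 \hf_n[f]\geq\kappa(f,|x|^{-1}f)-\varepsilon r^{-1}\|f\|_{\Sob^1}^2 .
\]
Using (\ref{coerc}) and $\|f\|^2\leq4r(f,|x|^{-1}f)$, we get
\[
 (1+C_0\varepsilon r^{-1})\,\hf_n[f]\geq(\kappa-4C_0^2\varepsilon)(f,|x|^{-1}f).
\]
Choose $\varepsilon$ with $4C_0^2\varepsilon<\kappa-\gamma'$. We conclude that
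there are $\rho_e,r_e,n_e$ such that
\begin{equation}\label{local2}
 \hf_n[f]\geq\gamma'(f,|x|^{-1}f)
\end{equation}
for $n\geq n_e$, $r\geq r_e$ and all $G_a$--symmetric $f\in\Sob^1$ supported in
$\Gamma(e,\rho_e,r)$.

\emph{Step 3: localization.} We may take $\rho_e$ constant on $G$--orbits. Choose
a finite $G$--invariant set of unit vectors $e$ such that the balls of radius
$\rho_e/2$ around them cover the unit sphere. Put
\[
 j_e(x)=\chi\bigl(\bigl|x/|x|-e\bigr|/\rho_e\bigr),\qquad
 J_e=j_e\Bigl(\sum_{e'}j_{e'}^2\Bigr)^{-1/2}.
\]
Each $J_e$ is homogeneous of degree zero and invariant under the stabilizer of
$e$, and $\sum_eJ_e^2=1$. Take a smooth $\sigma$ supported in $[1,4]$ with
$\sum_{k\in\mathbb{Z}}\sigma(2^{-k}t)^2=1$ for $t>0$, and set
$J_{e,k}(x)=J_e(x)\sigma(2^{-k}|x|)$. Then
$\sum_{e,k}|\nabla J_{e,k}|_n^2\leq C|x|^{-2}$. Let $f\in\Dom$ vanish for
$|x|<R$. If $R$ and $n$ are large, (\ref{local2}) applies to every nonzero
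$J_{e,k}f$. The IMS formula \cite{cfks} gives
\[
 \hf_n[f]\geq\sum_{e,k}\hf_n[J_{e,k}f]-C(f,|x|^{-2}f)
 \geq(\gamma'-C/R)(f,|x|^{-1}f).
\]
For large $R$ this is (\ref{barrier}).
\end{proof}

Lemma~\ref{lem:3}(a) shows that (\ref{barrier}) fails for $H$ whenever
$\gamma>\kappa$. Thus $\kappa$ is the exact strength of the Coulomb barrier, for
any statistics.

\section{Proof of the Main Theorem}\label{sec:4}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Assume (i), so that $\kappa>0$. Lemma~\ref{lem:5}(a) and Lemma~\ref{lem:4} with
$t_n=0$ give (\ref{decay}) and the convergent subsequence. The bound
(\ref{decay}) implies (ii). If $\En_n-\Sigma_n\to0$, the limiting eigenvalue is
$\Sigma$ by Lemma~\ref{lem:1}. Applied to the constant family, the compactness
excludes an infinite orthonormal sequence of eigenfunctions of $H$ with
eigenvalues in $(-\infty,\Sigma]$.

Now suppose that (i) fails, so that $\kappa\leq0$. By Lemma~\ref{lem:3}(a) there
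are radii $r_k\geq1$ with $r_{k+1}>5r_k$, and nonzero $f_k\in\Dom$ supported in
the shells $\{r_k\leq|x|\leq4r_k\}$, such that
\[
 \hf[f_k]\leq k^{-1}(f_k,|x|^{-1}f_k).
\]
Define $w(x)=k^{-1/2}|x|^{-1}$ on the $k$th shell and $w=0$ elsewhere. This is a
bounded, $G$--invariant $N$--body potential with $w=o(1/|x|)$. Hence
$H_n=H-w/n$ is an admissible family. Proper subsystems are unchanged, so
$\Sigma_n=\Sigma$.

For $k>n^2$ we have $\hf_n[f_k]<0$, and the $f_k$ have disjoint supports. By the
min--max principle, $H_n$ has infinitely many eigenvalues below $\Sigma$. They
accumulate only at $\Sigma$. For fixed $n$, the corresponding orthonormal
eigenfunctions are bounded in $\Sob^1$ and tend weakly to zero, so they tend to
zero in $L^2_{loc}$. We can therefore pick one of them, $\psi_n$, with
\[
 \Sigma-1/n<\En_n<\Sigma,\qquad\int_{|x|<n}|\psi_n|^2<1/n .
\]
This sequence spreads, so (ii) fails.
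\end{proof}

\section{Positive Ground States}\label{sec:5}

The converse in Theorem~\ref{th:main} uses a specially chosen family. When the
Pauli principle does not constrain the spatial wave function, we can prove a
converse for $H$ itself, and also a lower bound matching (\ref{decay}). We assume
the following.
\begin{itemize}
\item[R3] $H$ contains only pair potentials, with
$U_{ij}\in L^2_{loc}(\mathbb{R}^3)$ and $U_{ij}(r)=o(|r|^{-2})$. No species of
fermions with spin $s$ has more than $2s+1$ members.
\end{itemize}
Under R3 every cluster admits a constant spinor with the prescribed symmetry. The
bottom of the spectrum of the scalar operator $H^A$ does not change on
restriction to symmetric functions, and if it is an eigenvalue, it is simple with
a positive eigenfunction \cite{reed}. Thus $E(A)$ is the bottom of the
unrestricted scalar spectrum, and each ground state is the positive one times a
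constant spinor. In this section and in Appendix~\ref{sec:A} we therefore drop
spin and symmetry.

We call $H$ \emph{critically bound} if $E=\Sigma$ and there is an admissible
family $H_n\to H$ with $E_n<\Sigma_n$.

\begin{theorem}\label{th:pos}
Suppose that R3 holds and $E=\Sigma$.

(a) If $\kappa>0$ and $\psi$ is a ground state of $H$, then
\[
 \lim_{r\to\infty}r^{-1/2}\ln\|\psi\|_{L^2(|x|>r)}=-2\sqrt\kappa .
\]

(b) Suppose that there is a channel $\{A,A'\}$ with $Q_{A'}=0$, and that the
ground state densities of $A$ and $A'$ have finite second moments. Then $H$ has
no ground state.

(c) Suppose that $H$ is critically bound, and that each channel with three or
more fragments has at least two charged ones. Then $H$ has a ground state if and
only if no two--fragment channel contains a neutral fragment.
\end{theorem}

\begin{proof}
We use Lemma~\ref{lem:6} of Appendix~\ref{sec:A} and its notation.

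(a) The upper bound follows from (\ref{decay}) for the constant family. For the
lower bound fix $\varepsilon>0$. Choose a channel $a$ and a function $\theta$
supported where $W_a\leq\kappa+\varepsilon$. Uniformly for $|x^a|\leq2\sqrt r$ and
$\omega$ in the support of $\theta$,
\[
 I_a(x^a,r\omega)=W_a(\omega)r^{-1}+O(r^{-3/2}).
\]
Since $\tau(r)\to0$, we get $V(r)\leq(\kappa+\varepsilon+o(1))/r$. Let
$\beta=\kappa+2\varepsilon$ and $v=e^{-2\sqrt{\beta r}}$. Then
$v''+(d-1)r^{-1}v'=(\beta/r+O(r^{-3/2}))v$, so Lemma~\ref{lem:6} applies. The
exponent in (\ref{lower}) is $o(\sqrt r)$. Integrating (\ref{lower}) over
$r\leq|y|\leq r+1$ gives
\[
 \|\psi\|_{L^2(|x|>r)}\geq\exp\bigl(-2\sqrt{\beta r}-o(\sqrt r)\bigr).
\]
Now let $\varepsilon\to0$.

(b) Suppose that a ground state $\psi>0$ exists. Take $a=\{A,A'\}$, so that
$d=3$, and let $\theta$ be constant. For $i\in A$ and $j\in A'$ we have
\[
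 r_i-r_j=y_A-y_{A'}+\ell_{ij}(x^a),
\]
where $\ell_{ij}$ is linear and $y\mapsto y_A-y_{A'}$ is a multiple of an isometry
onto $\mathbb{R}^3$. If $|x^a|\leq2\sqrt r$ and $r=|y|$ is large, then
$|\ell_{ij}(x^a)|<|y_A-y_{A'}|/2$. By Newton's theorem the average over $\omega$
of the Coulomb part of $I_a$ equals $Q_AQ_{A'}/|y_A-y_{A'}|=0$. The rest of $I_a$
is $o(r^{-2})$. The finite second moments give $\tau(r)=o(1/r)$. Hence
$V(r)=o(r^{-2})$, and the exponent in (\ref{lower}) is bounded.

The function $v=r^{-5/4}$ satisfies $v''+2v'/r=\frac5{16}r^{-2}v$. By
Lemma~\ref{lem:6},
\[
 \|\psi\|^2\geq c\int^\infty r^{-5/2}r^2\,dr=\infty ,
\]
which is a contradiction.

(c) By Lemma~\ref{lem:3}(b), no channel contains opposite charges. So all channels
with three or more fragments are repulsive. If no two--fragment channel has a
neutral fragment, then all channels are repulsive. Theorem~\ref{th:main}, applied
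to the ground states of $H_n$, gives a ground state of $H$.

Conversely, let $\{A,A'\}$ be a channel with $Q_{A'}=0$. It suffices to check the
moment condition in (b). It is trivial for a single particle. It also holds for a
fragment whose energy lies below its own threshold, since the ground state then
decays exponentially \cite{agmon}.

Suppose that $E(A)=\Sigma(A)$. Any channel of $A$, together with $A'$, is a
channel of $H$ with at least three fragments, and so is repulsive. As $A'$ is
neutral, all channels of $A$ are repulsive. The ground state of $A$ then
satisfies (\ref{decay}) and has finite moments.

Finally, $E(A')=\Sigma(A')$ is impossible. A channel of $A'$, together with $A$,
would be a repulsive channel of $H$. The fragments of $A'$ would then have no
opposite charges and total charge zero, so they would all be neutral. This leaves
at most one charged fragment, a contradiction.
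\end{proof}

\section{Applications}\label{sec:6}

\subsection{Three Coulomb charges}\label{sec:6.1}

Consider three distinguishable particles with pure Coulomb interaction, fixed
masses and charges $\{q_1,q_2,-1\}$, where $q_1,q_2>0$. The system is
\emph{stable} if $E<\Sigma$. The stable points $(q_1,q_2)$ form an open set, whose
boundary in the open quadrant is the \emph{stability border}; see
Ref.~\onlinecite{kmrw} for its shape. Let $\mu_{i3}$ be the reduced mass of the
pair $\{i,3\}$. The \emph{upper sector} is the set
$\mu_{23}q_2^2\geq\mu_{13}q_1^2$, and the \emph{lower sector} is defined by the
reverse inequality. The dividing line belongs to both.

\begin{theorem}\label{th:three}
At a point of the stability border, $H$ has a bound state at threshold if and
only if both of the following hold: $q_2>1$ if the point is in the upper sector,
and $q_1>1$ if the point is in the lower sector.
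\end{theorem}

\begin{proof}
On the border $H$ is critically bound. The pair $\{i,3\}$ has a ground state with
energy $-\mu_{i3}q_i^2/2$, and $E(\{1,2\})=0$. So $\{\{2,3\},\{1\}\}$ is a channel
exactly in the upper sector, $\{\{1,3\},\{2\}\}$ is a channel exactly in the lower
sector, and there are no others. By Lemma~\ref{lem:3}(b), a pair occurring in a
channel has charge $q_i-1\geq0$. Now apply Theorem~\ref{th:pos}(c).
\end{proof}

Theorem~2 of Ref.~\onlinecite{gridnev} treats the curved arcs of the border and
the interior of its straight segments. Theorem~\ref{th:three} also covers the
points where they meet, at which there is no bound state, and the cusp on the
dividing line.

\begin{remark}
The condition on channels in Theorem~\ref{th:pos}(c) holds automatically for any
system of at most four charged particles, since a channel with three or more
fragments then contains two single particles. It also holds for any number of
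charged particles if only one of them is positive. For critically bound systems
of these two types, under R3, Theorem~\ref{th:pos}(c) is a complete criterion.
\end{remark}

\subsection{Negative atomic ions}\label{sec:6.2}

Consider a nucleus of charge $Z>0$ and mass $M\in(0,\infty]$, with $N_e\geq2$
electrons of any spin and statistics. Let $E(Z,N_e)$ be the bottom of the
spectrum. A cluster consisting only of electrons has energy zero, so
$\Sigma=E(Z,N_e-1)$. Following Ref.~\onlinecite{bfls}, we call $Z_{cr}$
\emph{critical} if $E(Z_{cr},N_e)=E(Z_{cr},N_e-1)$ and there are $Z_n\to Z_{cr}$
with $E(Z_n,N_e)<E(Z_n,N_e-1)$.

\begin{theorem}\label{th:atom}
Let $Z_{cr}$ be critical.

(a) If $Z_{cr}<N_e-1$, the atom has a ground state at $Z_{cr}$. The ground states
at $Z_n$ do not spread, and they satisfy (\ref{decay}).

(b) If the electrons are bosons, a ground state at $Z_{cr}$ exists if and only if
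$Z_{cr}<N_e-1$.
\end{theorem}

\begin{proof}
A cluster of two or more electrons has no ground state, because its energy is
zero and its quadratic form is strictly positive. So each channel consists of a
core, which contains the nucleus, and $j\geq1$ single electrons. If $j\geq2$, the
channel is repulsive: it has at least two charged fragments, and
Lemma~\ref{lem:3}(b) excludes opposite charges. If $j=1$, the core has charge
$Z_{cr}-N_e+1$. For $Z_{cr}<N_e-1$ this is negative, so all channels are
repulsive, and (a) follows from Theorem~\ref{th:main}.

Let $Z_{cr}\geq N_e-1$. For $j\geq2$ the core would be positive, which
Lemma~\ref{lem:3}(b) excludes. So the channels have $j=1$. Since $E=\Sigma$, the
same lemma shows that the core is neutral. Theorem~\ref{th:pos}(c) now gives (b).
\end{proof}

Part (a) is Gridnev's conjecture. In the notation of the Introduction, one always
has $Z_{cr}\leq N_e-K$. For $M=\infty$, the cases in (a) not covered by
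Ref.~\onlinecite{bfls} are therefore $Z_{cr}=N_e-K$ with $K\geq2$. There the core
is neutral, and the barrier comes only from the repulsion between the escaping
electrons. Part (b) extends Goto's result for atoms \cite{goto} to a moving
nucleus. Part (a) also holds for molecules with fixed nuclei of total charge $Z$:
regard the nuclei as one infinitely heavy particle, and put the $O(r^{-2})$
difference between their potential and $-Z/|r|$ into $U_{ij}$.

We close with what is not decided here. When some channel is not repulsive,
Theorem~\ref{th:main} gives a family whose eigenfunctions spread, but a particular
family may still produce a bound state at threshold. Outside the scope of
Theorem~\ref{th:pos} we give no criterion for this, and a general one cannot
depend on the charges alone. Three neutral particles at a zero energy threshold
can have an $L^2$ ground state or not, depending on whether a pair has a zero
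energy resonance \cite{gridnev3}. Two neutral spin--polarized fermions at critical
coupling have a $p$--wave bound state \cite{ks}, although their only channel is
neutral. In particular, we make no claim about fermionic atoms at $Z_{cr}=N_e-1$
when R3 fails.

\appendix

\section{Lower Bound on Positive Solutions}\label{sec:A}

Assume R3, and let $\psi$ be a ground state of $H$ with energy $\Sigma$. The
potentials belong to the Kato class. We use the following consequences
\cite{as,simon}: the ground states of $H$ and of its clusters are bounded,
continuous and strictly positive, and $\psi$ satisfies Harnack's inequality on
all unit balls with a common constant. Thus $w=\ln\psi$ lies in $\Sob^1_{loc}$ and
\begin{equation}\label{harnack}
 |w(x)-w(x')|\leq C(1+|x-x'|).
\end{equation}

Let $a$ be a channel and $d=\dim X_a$. Let $\varphi(x^a)>0$ be the normalized
product of the ground states of its fragments. Write $y=r\omega$, with $\omega$ on
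the unit sphere of $X_a$. Let $\theta(\omega)$ be real, smooth and supported in
$X_a'$, with $\int\theta^2d\omega=1$. For large $r$ define
\begin{gather*}
 \tau(r)=\int_{|x^a|\geq\sqrt r}\varphi^2dx^a,\\
 V(r)=\Bigl[\sup_{|x^a|\leq2\sqrt r}\int\theta^2I_a(x^a,r\omega)\,d\omega\Bigr]_+
 +\frac1{r^2}\int|\nabla\theta|^2d\omega+\frac{C_1\tau(r)}r ,
\end{gather*}
where $C_1$ is a constant fixed in the proof.

\begin{lemma}\label{lem:6}
Let $v(r)>0$ be a $C^2$ function with $v\to0$ as $r\to\infty$ and
$v''+(d-1)r^{-1}v'\geq Vv$ for large $r$. Then there are $c,C>0$ such that for
large $r$
\begin{equation}\label{lower}
 \iint\psi(x^a,r\omega)^2\,dx^ad\omega\geq
 c\,v(r)^2\exp\Bigl(-C\int_1^r\tau(s)s^{-1/2}ds\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
We work on $r\geq r_0$, with $r_0$ large. Let $\varphi_r$ be the function
$\varphi(x^a)\chi(|x^a|/(2\sqrt r))$, normalized in $L^2(X^a)$. The derivatives of
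the cutoff are supported in $\sqrt r\leq|x^a|\leq2\sqrt r$. They are
$O(r^{-1/2})$ with respect to $x^a$ and $O(r^{-1})$ with respect to $r$. Since
$\sum_{A\in a}H^A\varphi=\Sigma\varphi$, we obtain, for a suitable $C_1$,
\begin{equation}\label{cut}
 \Bigl(\varphi_r,\Bigl[\sum_{A\in a}H^A-\Sigma\Bigr]\varphi_r\Bigr)
 +\|\partial_r\varphi_r\|^2\leq\frac{C_1\tau(r)}r,\qquad
 \|\partial_r(\varphi_r^2)\|_{L^1}\leq\frac{C_1\tau(r)}r .
\end{equation}
The normalization also gives $(\varphi_r,\partial_r\varphi_r)=0$.

Let $\zeta\in\Sob^1$ be real with compact support in $(r_0,\infty)$, and put
$F=\varphi_r(x^a)\theta(\omega)\zeta(r)$. By (\ref{cut}),
\begin{equation}\label{up}
 \hf[F]\leq\int(\zeta'^2+V\zeta^2)\,r^{d-1}dr .
\end{equation}
The function $F$ is bounded, lies in $\Sob^1$ and has compact support. We may
therefore test $(H-\Sigma)\psi=0$ with $F^2/\psi$, which gives
$\hf[F]=\int|\nabla F-F\nabla w|^2dx$. Keep only the derivative with respect to
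$r$, and for each $r$ project onto the unit vector $\varphi_r\theta$. This yields
\begin{equation}\label{down}
 \hf[F]\geq\int(\zeta'-p\zeta)^2\,r^{d-1}dr,\qquad
 p(r)=\iint\varphi_r^2\theta^2\,\partial_rw\,dx^ad\omega ,
\end{equation}
where $p\in L^2_{loc}$.

Put $u(r)=\exp\int_{r_0}^rp$ and $V_1=(v''+(d-1)r^{-1}v')/v$, so that
$V_1\geq V\geq0$. For $\eta=\zeta^2/u$ we have
$u'\eta'=2p\zeta\zeta'-p^2\zeta^2$. Hence (\ref{up}) and (\ref{down}) imply
\begin{equation}\label{super}
 \int(u'\eta'+V_1u\eta)\,r^{d-1}dr\geq0 .
\end{equation}
This extends to all nonnegative $\eta\in\Sob^1$ with compact support in
$(r_0,\infty)$, because such an $\eta$ is the $\Sob^1$ limit of
$(\sqrt\eta-\delta)_+^2$ as $\delta\downarrow0$.

The function $v_0=v/v(r_0)$ satisfies (\ref{super}) with equality. For $\delta>0$
the function $\eta=(v_0-u-\delta)_+$ has compact support in $(r_0,\infty)$, since
$u(r_0)=1$, $u>0$ and $v_0\to0$. Subtracting the relations for $v_0$ and $u$ gives
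$\int\eta'^2r^{d-1}dr\leq0$, so $\eta=0$. Thus $u\geq v_0$.

Finally, consider the mean of the logarithm,
\[
 g(r)=\iint\varphi_r^2\theta^2\,w(x^a,r\omega)\,dx^ad\omega .
\]
It is locally absolutely continuous. Since $\int\partial_r(\varphi_r^2)dx^a=0$,
\[
 g'(r)-p(r)=\iint\partial_r(\varphi_r^2)\,\theta^2
 \bigl[w(x^a,r\omega)-w(0,r\omega)\bigr]dx^ad\omega .
\]
By (\ref{harnack}) and (\ref{cut}), the right side is at most
$C\tau(r)r^{-1/2}$ in absolute value. Therefore
\[
 g(r)\geq g(r_0)+\ln v_0(r)-C\int_{r_0}^r\tau(s)s^{-1/2}ds .
\]
Jensen's inequality and the uniform boundedness of $\varphi_r\theta$ give
\[
 e^{2g(r)}\leq\iint\varphi_r^2\theta^2\psi^2\,dx^ad\omega
 \leq C\iint\psi^2\,dx^ad\omega ,
\]
and (\ref{lower}) follows.
\end{proof}

\end{document}
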